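\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Exponential length with prescribed invariant]{$C^*$ exponential length of commutator unitaries in simple $C^*$-algebras with prescribed invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
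Commutator unitaries have exponential length at most $2\pi$ in simple $AH$ algebras with slow dimension growth, in the Jiang-Su algebra and in the Cuntz algebras. We prove that no condition on $K$-theory and traces implies such a bound. Every unital simple separable infinite dimensional $C^*$-algebra $D$ embeds into a unital simple separable $C^*$-algebra $A$, nuclear if $D$ is, with the same traces and the same stable and nonstable $K$-theory, whose commutator unitaries have unbounded exponential length and rank. The real rank of $A$ is also infinite. In particular, there is a simple nuclear properly infinite $C^*$-algebra with connected unitary group and infinite exponential length, and every unital classifiable $C^*$-algebra shares its Elliott invariant with a simple nuclear $C^*$-algebra which is not $\cZ$-stable.
\end{abstract}

\maketitle

\section{Introduction}

For a unital $C^*$-algebra $A$, the identity component $U_0(A)$ of the unitary group $U(A)$ consists of the finite products of exponentials $e^{ih}$ with $h$ self-adjoint. Phillips and Ringrose \cite{PR} and Ringrose \cite{Ri} introduced two ways to measure such a product.

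\begin{defn}
Let $u\in U_0(A)$, and consider all factorizations $u=e^{ih_m}\cdots e^{ih_1}$ with $h_j=h_j^*\in A$. The exponential rank $cer(u)$ is the least possible $m$, and the exponential length $cel(u)$ is the infimum of $\sum_j\|h_j\|$. Their suprema over $U_0(A)$ are written $cer(A)$ and $cel(A)$.
\end{defn}

The number $cel(u)$ is the distance from $u$ to $1$ in the path metric of $U(A)$ \cite{Ri}. Cutting a path into pieces of length less than $2$ shows that
\begin{equation}\label{E:rank}
cel(u)<2m\quad\Longrightarrow\quad cer(u)\leq m .
\end{equation}
Lin \cite{Lin93} proved that real rank zero implies $cel(A)\leq\pi$. Phillips showed that traces can force $cel(A)=\infty$ through the determinant \cite{Ph95}, and that $cer(M_n(C(X)))$ can be arbitrarily large \cite{Ph94}. The determinant obstruction disappears on commutators.

\begin{defn}
Let $DU(A)$ be the commutator subgroup of $U_0(A)$ and $CU(A)$ its closure. The suprema of $cel(u)$ and $cer(u)$ over $CU(A)$ are written $cel_{CU}(A)$ and $cer_{CU}(A)$.
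\end{defn}

The bound $2\pi$ appears for both finite and infinite algebras.

\medskip
\noindent{\bf Theorem A} (a special case of Lin \cite[Theorem 4.6]{Lin14}). If $A$ is the Jiang-Su algebra $\cZ$, or a unital simple $AH$ algebra with slow dimension growth, then $cel_{CU}(A)\leq2\pi$.

\medskip
\noindent{\bf Theorem B} (Li, Li and Vel\'azquez Ruiz \cite{LLV}). The equality $cel_{CU}(A)=2\pi$ holds for $A=M_n(\cZ)$, and for every unital $AH$ algebra of nonzero real rank which has the ideal property and no dimension growth.

\medskip
\noindent{\bf Theorem C} (Phillips \cite{Ph02}). Every unital $\cO_\infty$-stable $C^*$-algebra has exponential length at most $2\pi$ and real rank at most one.

\medskip
The value $2\pi$ was first attained by Pan and Wang \cite{PW}. Computations for reduced free products were recently made by Elliott, Li and Niu \cite[Section 11]{ELN}.

The lower bounds in \cite{LLV,PW,Ph94,Ph95} come from traces or from finite dimensional representations. This raises two questions. Can information on $K$-theory and traces, even including the homotopy type of the unitary groups, guarantee that a simple nuclear $C^*$-algebra has $cel_{CU}(A)<\infty$? Is exponential length finite in properly infinite $C^*$-algebras, which have neither traces nor finite dimensional representations? We answer both in the negative, the first one for every value of the invariant.

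\medskip
\noindent{\bf Main Theorem.} {\it Let $D$ be a unital simple separable infinite dimensional $C^*$-algebra. There is a unital inclusion $D\subset A$, with $A$ simple and separable, and nuclear if $D$ is nuclear, such that:
\begin{enumerate}
\item the inclusion is an asymptotic homotopy equivalence; in particular it preserves $K$-theory, the Murray-von Neumann semigroup and the homotopy groups of $U(M_n(\,\cdot\,))$;
\item every tracial state of $D$ has a unique extension to a tracial state of $A$;
\item $cel_{CU}(M_n(A))=cer_{CU}(M_n(A))=RR(M_n(A))=\infty$ for all $n\geq1$.
\end{enumerate}}

\medskip
Simple algebras of large real and stable rank go back to Villadsen \cite{Vi}. R{\o}rdam \cite{Ro03} and Toms \cite{To08} showed that simple nuclear algebras with certain Elliott invariants are not determined by them, and Toms' example is not detected by continuous homotopy invariant functors. The Main Theorem shows that this failure occurs at the invariant of every unital classifiable algebra. Recent work shows that $K_1$-injectivity can fail for simple algebras \cite{To26} and for properly infinite algebras \cite{PI}; see also \cite{MZ} for infinite simple nuclear algebras which are not purely infinite. Our obstruction is metric. For $D=\cO_2$ the group $U(A)$ is weakly contractible and has infinite diameter.

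The proof has two parts. First we adjoin to $D\subset\cB(H)$ the rank one operators made from variable vectors of $H$. In the resulting algebra we detect long paths on the unit sphere of $H$, although this sphere is contractible. The tool is a degree argument for maps $x\mapsto a(x)x+c(x)$ whose coefficients $a(x)$ need not be Fredholm. For Fredholm coefficients such degrees are due to Shnirel'man \cite{Sh} and to Fitzpatrick and Pejsachowicz \cite{FP}. The use of a variable vector and a fixed point theorem goes back to Dixmier and Douady \cite{DD}. Our long paths are the classical broken geodesic cycles (see \cite{BS}), and loop spaces were applied to exponential rank in \cite{Ph94}. In the second part we make the algebra simple by changes which are small in the strict topology. Here we use excision \cite{AAP}, Voiculescu's homotopy argument \cite{Vo}, and the generalized inductive limits of Blackadar and Kirchberg \cite{BK}.

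Section 2 fixes notation and defines the auxiliary algebra. Section 3 contains the lower bounds, and Section 4 the proof of the Main Theorem. Section 5 treats classifiable and properly infinite algebras.

\section{Notation and known results}

Inner products are linear in the first variable, and $\theta_{\xi,\eta}\zeta=\langle\zeta,\eta\rangle\xi$. We abbreviate unital completely positive to ucp. A map $\varphi$ is \emph{$(F,\eps)$-multiplicative} if $\|\varphi(ab)-\varphi(a)\varphi(b)\|\leq\eps$ for $a,b\in F$. The real rank satisfies $RR(A)\leq k-1$ if the self-adjoint $k$-tuples with $\sum_ja_j^2$ invertible are dense among all self-adjoint $k$-tuples \cite{BP}. We use freely the Choi-Effros lifting theorem, the permanence of nuclearity under extensions and quotients, and quasicentral approximate units, which in the separable case can be chosen with $e_{j+1}e_j=e_j$ (see \cite{Bl}).

\begin{prop}[Leray-Schauder \cite{LS}]\label{P:LS}
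Let $X$ be a real Banach space and $V$ a bounded relatively open subset of $X\times[-1,1]$, with slices $V_s$. Let $T(x,s)=x+K(x,s)$, where $K:\overline V\to X$ is continuous with relatively compact range. If $T$ has no zero on the relative boundary of $V$, then $\deg(T(\cdot,s),V_s,0)$ does not depend on $s$.
\end{prop}

The degree vanishes when there is no zero, and it is unchanged on removing a closed set containing no zero. An invertible affine map which differs from the identity by a map of finite rank has degree $\pm1$ on every ball around its zero.

\begin{prop}[\cite{AAP}, Proposition 2.2]\label{P:exc}
For a pure state $\nu$ of a separable $C^*$-algebra $D$, there are positive elements $e_n\in D$ of norm one with $\|e_nde_n-\nu(d)e_n^2\|\to0$ for all $d\in D$.
\end{prop}

\begin{prop}\label{P:CU}
If a self-adjoint element $h$ of a unital $C^*$-algebra $A$ is annihilated by all tracial states, then $e^{ih}\in CU(A)$.
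\end{prop}

This is well known. By \cite{CP}, $h$ is a limit of sums of elements $i[a,b]$ with $a,b$ self-adjoint, and one applies the Trotter formulas for sums and commutators.

\begin{defn}\label{D:retract}
A unital subalgebra $D\subset A$ is an \emph{asymptotic deformation retract} if there is an asymptotic morphism $(\Theta_r)_{r\geq1}:A\to C([0,1],A)$, in the sense of \cite{CH}, such that
$$
\Theta_r(a)(1)\to a,\qquad \dist(\Theta_r(a)(0),D)\to0,\qquad \Theta_r(d)\to d\qquad(r\to\infty)
$$
for all $a\in A$ and $d\in D$.
\end{defn}

\begin{rem}\label{R:retract}
Evaluation at $0$ then gives an asymptotic morphism $A\to D$ which is a homotopy inverse of the inclusion. Unital asymptotic morphisms act, by functional calculus, on homotopy classes of projections and of unitaries. Hence $C(Y,M_n(D))\to C(Y,M_n(A))$ is bijective on both kinds of classes, for every compact metric space $Y$ and every $n$. For separable algebras the inclusion is an $E$-equivalence, and so a $KK$-equivalence if both are nuclear \cite{CH}.
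\end{rem}

{\bf From now on $D$ is unital, simple, separable and infinite dimensional.} We fix a pure state $\nu$ of $D$, and regard $D$ as acting on its GNS space $H$, with cyclic vector $\xi_\nu$. Note that $D$ contains no nonzero compact operator.

\begin{defn}
Let $\Omega$ be the set of sequences $x=(x_1,x_2,\dots)$ in the closed unit ball of $H$. Let $B\subset\ell^\infty(\Omega,\cB(H))$ be the $C^*$-algebra generated by the constant functions with values in $D$ and by the functions
$$
\theta_{ij}(x)=\theta_{x_i,x_j},\qquad i,j\geq1 .
$$
Let $I$ be the closed ideal generated by the $\theta_{ij}$. For $t\in[0,1]$ put $\beta_t(b)(x)=b(tx)$, and write $q=\beta_0$.
\end{defn}

The map $\beta_t$ fixes $D$ and multiplies $\theta_{ij}$ by $t^2$. So $(\beta_t)$ is a pointwise norm continuous path of unital endomorphisms of the separable algebra $B$, with $\beta_s\beta_t=\beta_{st}$. We have $B=D+I$, and $q$ maps $B$ onto $D$ with kernel $I$.

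\begin{lem}\label{L:B}
Every element of $B\setminus I$ is full in $B$, and every tracial state of $B$ vanishes on $I$. If $D$ is nuclear, so is $B$.
\end{lem}

\begin{proof}
The algebra $\theta_{jj}B\theta_{jj}$ is commutative, and $\theta_{ij}^*\theta_{ij}\leq\theta_{jj}$. Thus each $\theta_{ij}$ has rank at most one in every irreducible representation of $B$, and $I$ is liminal. This gives the last assertion.

Suppose that a proper ideal $J$ is not contained in $I$. Since $B/I$ is simple, $B/J$ is a unital quotient of $I$. It therefore has a nonzero finite dimensional representation, and so does $D$, which is impossible. Similarly, if a tracial state did not vanish on $I$, the weak closure of $I$ in its GNS representation would be a nonzero finite type I von Neumann algebra containing $D$ unitally. Again $D$ would have a finite dimensional representation.
\end{proof}

\section{Exponential length in multiplier algebras}

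Until Theorem \ref{T:mult}, we only use that $D\subset\cB(H)$ contains the identity and no nonzero compact operator. The results therefore apply to $M_n(D)\subset\cB(H^n)$ as well.

\begin{defn}
Let $Z$ be a metric space and $x=(x_1,\dots,x_k):Z\to H^k$ a bounded continuous map. Call a map $Z\to H$ \emph{elementary} if it is a finite sum of maps
$$
z\mapsto f(z)\,d\,x_j(z)\quad\text{and}\quad z\mapsto f(z)v,\qquad f\in C_b(Z),\ d\in D,\ v\in H .
$$
Let $\cQ(Z,x)$ be the space of uniform limits of elementary maps.
\end{defn}

This space is a module over $C_b(Z)$ and over $D$. The next lemma is the main tool. Its idea is to count only those zeros of $a(x)x+c(x)$ at which $a(x)$ is invertible. A small perturbation separates them from all other zeros.

\begin{lem}\label{L:degree}
Let $G\subset H^k$ be bounded and open. Let $\sigma:\overline G\times[0,1]\to H^k$ have components in $\cQ(\overline G\times[0,1],x)$, where $x$ is the first coordinate. Assume that
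\begin{enumerate}
\item $\sigma$ is bounded away from zero on $\partial G\times[0,1]$;
\item $\sigma(\cdot,0)$ vanishes at a point $x^0\in G$, and is bounded away from zero outside every neighbourhood of $x^0$;
\item $\sigma(\cdot,0)$ has an invertible real Fr\'echet derivative $L$ at $x^0$, and $L-1$ has finite rank.
\end{enumerate}
Then $\inf_{x\in\overline G}\|\sigma(x,1)\|=0$.
\end{lem}

\begin{proof}
Suppose that the infimum is positive.

\smallskip
{\bf Step 1.} Put $\ell(x)=L(x-x^0)$. Choose an open ball around $x^0$, with closure in $G$, on which $\|\sigma(x,0)-\ell(x)\|\leq\frac12\|\ell(x)\|$. Let $\chi:\overline G\to[0,1]$ be continuous, zero outside this ball, and equal to $1$ on a smaller closed ball $N$ around $x^0$. Extend $\sigma$ by
$$
\sigma(x,s)=(1-|s|\chi(x))\sigma(x,0)+|s|\chi(x)\ell(x),\qquad -1\leq s\leq0 .
$$
There is $\eps>0$ such that $\|\sigma\|\geq2\eps$ on
$$
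Y=(\partial G\times[-1,1])\cup(\overline G\times\{1\})\cup((\overline G\setminus\operatorname{int}N)\times\{-1\}).
$$
Approximate $\sigma$ within $\eps/2$ on $\overline G\times[0,1]$ by a map with elementary components, and extend it by the same formula. Since $\ell(x)-x$ takes values in a finite dimensional space, we obtain
$$
\tau(x,s)=a(x,s)x+c(x,s),\qquad (x,s)\in\overline G\times[-1,1].
$$
Here $a$ and $c$ are bounded and continuous, with values in finite dimensional subspaces $\mathcal A\subset M_k(D)$ and $\mathcal C\subset H^k$. Moreover $\|\tau\|>\eps$ on $Y$, while $a=1$ and $\tau=\ell$ on $N\times\{-1\}$.

\smallskip
{\bf Step 2.} Let $R=\sup_{x\in G}\|x\|$, and choose $0<\delta<1$ with $3\delta R<\eps$. Let $K\subset\mathcal A$ be a compact set containing the range of $a$, and put
$$
K_0=\{b\in K:\min Sp(bb^*)\leq\delta^2\}.
$$
Cover the compact set $K_0$ by open balls of radius $\delta$ with centres $b_1,\dots,b_p\in K_0$. The element $(4\delta^2-b_ib_i^*)_+$ of $M_k(D)$ is nonzero, so its range is infinite dimensional. We can therefore choose successively unit vectors $y_i$ in these ranges, with $y_i$ orthogonal to $\mathcal C$, and to $y_j$ and $\mathcal A\mathcal A^*y_j$ for $j<i$. Then $\|b_i^*y_i\|\leq2\delta$, and for each $b\in\mathcal A$ the vectors $b^*y_i$ are mutually orthogonal.

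Take continuous functions $f_i:K\to[0,1]$, vanishing outside the respective balls, with $\sum_if_i^2\leq1$ and with equality on $K_0$. Put $y(b)=\sum_if_i(b)y_i$. Then $\|y(b)\|\leq1$, with equality on $K_0$, and
$$
\|b^*y(b)\|^2=\sum_if_i(b)^2\|b^*y_i\|^2\leq9\delta^2 .
$$
The map $\tau'=\tau+\eps\,y(a)$ has no zero on $Y$. It also has no zero at a point where $a\in K_0$, because at such a point
$$
|\langle\tau',y(a)\rangle|=|\langle x,a^*y(a)\rangle+\eps|\geq\eps-3\delta R>0 .
$$

\smallskip
{\bf Step 3.} Consider the relatively open set
$$
V=\{(x,s)\in G\times[-1,1]: a(x,s)\text{ is invertible and }\|a(x,s)^{-1}\|<1/\delta\}.
$$
On $\overline V$ the operator $a$ is invertible, with $\|a^{-1}\|\leq1/\delta$, and $a^{-1}$ takes values in a compact set. Hence
$$
T=a^{-1}\tau'=x+a^{-1}(c+\eps\,y(a))
$$
has the form required in Proposition \ref{P:LS}. At a boundary point of $V$, either $x\in\partial G$, or $\|a^{-1}\|=1/\delta$ and so $a\in K_0$. By Step 2, $T$ has no zero there. Thus $\deg(T(\cdot,s),V_s,0)$ is constant.

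For $s=1$ there is no zero, and the degree is $0$. For $s=-1$ all zeros lie in the interior of $N\subset V_{-1}$, where $T=\ell+\eps\,y(1)$. As $\|\ell\|>\eps$ on $\partial N$, the degree equals that of $\ell$, which is $\pm1$. This is a contradiction.
\end{proof}

Fix a unit vector $\omega\in H$ and an integer $k\geq1$. Put
$$
\Sigma=\{v\in H:\|v\|=1,\ \operatorname{Re}\langle v,\omega\rangle=0\},\qquad Z_k=\Sigma^k\times[0,k].
$$
We write the points of $Z_k$ as $(\xi,t)$ with $\xi=(\xi_1,\dots,\xi_k)$, and define
\begin{equation}\label{E:gamma}
\gamma(\xi,t)=\cos(\pi t)\,\omega+|\sin(\pi t)|\,\xi_j,\qquad j-1\leq t\leq j .
\end{equation}
Then $\gamma\in\cQ(Z_k,\xi)$. The path $\gamma(\xi,\cdot)$ runs with speed $\pi$ along $k$ great half circles between $\omega$ and $-\omega$.

The \emph{broken line} through vectors $\zeta_0,\dots,\zeta_{l+1}$ is the path on $[0,l+1]$ which equals $\zeta_i$ at $i$ and is affine between consecutive integers.

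\begin{prop}\label{P:broken}
Let $\zeta_0,\dots,\zeta_{l+1}\in\cQ(Z_k,\xi)$, where $\zeta_0=\gamma$ and $\zeta_{l+1}$ takes values in $\bC\omega$. Suppose that the broken line through $\zeta_0(z),\dots,\zeta_{l+1}(z)$ is bounded away from zero, uniformly in $z\in Z_k$. Then $k\leq2l$.
\end{prop}

\begin{proof}
Choose orthonormal vectors $\omega_1,\dots,\omega_k$ orthogonal to $\omega$. If $S\subset\{1,\dots,k\}$ and $W$ is a complex subspace with $\dim W<|S|$, then
\begin{equation}\label{E:dim}
\sum_{j\in S}\dist(\omega_j,\bC\omega+W)^2\geq|S|-\dim W\geq1 .
\end{equation}

Let $\Gamma(\xi,t,\cdot)$ be the broken line at $(\xi,t)$, and choose $0<c\leq1\leq C$ with $c\leq\|\Gamma\|\leq C$. In the rectangle $[0,k]\times[0,l+1]$, let $p_0(t)=(t,0)$, and let $p_1(t)$, $0\leq t\leq k$, run from $(0,0)$ to $(k,0)$ along the other three sides. Put
$$
\gamma_s(\xi,t)=\Gamma(\xi,(1-s)p_0(t)+sp_1(t)),\qquad 0\leq s\leq1 .
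$$
Then $\gamma_0=\gamma$, and $\gamma_s(\xi,t)=\pm\omega$ for $t\in\{0,k\}$.

A vector $x_j$ which is not a real multiple of $\omega$ can be written uniquely as $x_j=t_j\omega+r_j\xi_j$, with $t_j$ real, $r_j>0$ and $\xi_j\in\Sigma$. In these coordinates define
$$
G=\Big\{x\in H^k:\ 0<t_1<\dots<t_k<k,\quad \frac1{2C}<r_j<\frac2c\ \text{ for all }j\Big\},
$$
$$
\sigma_j(x,s)=r_j\gamma_s(\xi,t_j)-\omega_j,\qquad 1\leq j\leq k .
$$
Since $\xi_j=r_j^{-1}(x_j-t_j\omega)$, each $\sigma_j$ belongs to $\cQ(\overline G\times[0,1],x)$. We check the hypotheses of Lemma \ref{L:degree}.

(1) Let $x\in\partial G$. If $r_j$ equals $1/(2C)$ or $2/c$, then $\|\sigma_j\|\geq1/2$. If $t_1=0$ or $t_k=k$, then $\|\sigma_1\|\geq1$ or $\|\sigma_k\|\geq1$. If $t_j=t_{j+1}$, then $\|\sigma_j\|^2+\|\sigma_{j+1}\|^2\geq1$, by (\ref{E:dim}) with $W=\bC\gamma_s(\xi,t_j)$.

(2) The map $\sigma(\cdot,0)$ vanishes at the point $x^0$ given by $x_j^0=(j-\frac12)\omega+\omega_j$. Consider a sequence in $\overline G$ along which $\sigma(\cdot,0)\to0$. Then $r_j\cos(\pi t_j)=\operatorname{Re}\langle\sigma_j,\omega\rangle\to0$. Along a subsequence, $t_j\to i(j)-\frac12$ for a nondecreasing map $i$ of $\{1,\dots,k\}$ into itself. It follows that $r_j\xi_{i(j)}\to\omega_j$, so $r_j\to1$ and $\xi_{i(j)}\to\omega_j$. The $\omega_j$ are distinct, so $i$ is injective and hence is the identity. Thus the subsequence converges to $x^0$.

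(3) Near $x^0$ we have
$$
\sigma_j(x,0)=r_j\cos(\pi t_j)\,\omega+|\sin(\pi t_j)|(x_j-t_j\omega)-\omega_j .
$$
This depends only on $x_j$. Its derivative at $x_j^0$ multiplies $\omega$ by $\pm\pi$, and is the identity on the real orthogonal complement of $\omega$.

Lemma \ref{L:degree} gives $\inf_x\|\sigma(x,1)\|=0$. On the other hand, for fixed $\xi$ the entire path $\gamma_1(\xi,\cdot)$ lies in $\bC\omega+W$, where $W$ is spanned by the $2l$ vectors $\zeta_i(\xi,0)$ and $\zeta_i(\xi,k)$, $1\leq i\leq l$. If $2l<k$, then (\ref{E:dim}) gives $\|\sigma(x,1)\|\geq1$ for all $x$, a contradiction.
\end{proof}

Up to a phase, one exponential costs only two segments, whatever the norm of the exponent.

\begin{lem}\label{L:two}
For every $R>0$ there is $\kappa>0$ with the following property. If $h$ is a self-adjoint operator with $\|h\|\leq R$, and $\eta$ is a unit vector with $\langle h\eta,\eta\rangle=0$, then the broken line through $\eta$, $(1+h)\eta$, $e^{ih}\eta$ stays at distance at least $\kappa$ from zero.
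\end{lem}

\begin{proof}
On the first segment, $\|\eta+sh\eta\|\geq1$. The second consists of the vectors $g_s(h)\eta$, where
$$
g_s(\lambda)=(1-s)(1+\lambda)+se^{i\lambda},\qquad0\leq s\leq1 .
$$
Each $g_s$ has at most one real zero. This is clear for $s\in\{0,1\}$. Otherwise a real zero satisfies $\lambda\in\pi\bZ$ and $|1+\lambda|=s/(1-s)$, so two distinct zeros would have sum $-2\notin\pi\bZ$. Also $g_s(0)=1$. Hence $\int|g_s|^2\,d\mu>0$ for every probability measure $\mu$ on $[-R,R]$ with mean zero. The pairs $(s,\mu)$ form a compact set, so the integrals have a positive lower bound. Apply this to the spectral measure of $h$ at $\eta$.
\end{proof}

We let $B$ act on $I$ by multipliers.

\begin{thm}\label{T:mult}
Let $A$ be a unital $C^*$-subalgebra of the multiplier algebra $M(I)$. Suppose that every self-adjoint element of $B$ is the strict limit of a bounded sequence of self-adjoint elements of $A$. Then, for every $n$, the functions $cer$ and $cel$ are unbounded on $DU(M_n(A))$, and $RR(M_n(A))=\infty$.
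\end{thm}

\begin{proof}
The hypothesis passes to $n\times n$ matrices. We apply the preceding results to $M_n(D)\subset\cB(H^n)$, with a unit vector $\omega\in H^n$.

\smallskip
{\bf Step 1. Evaluation.} Let $\cQ=\cQ(Z,x)$, and let $\eta_0=\omega,\eta_1,\dots,\eta_N\in\cQ$ have norm at most one. Listing the components of the vectors $\eta_j(z)\in H^n$, followed by zeros, defines a map $Z\to\Omega$. Composition with it is a homomorphism
$$
E:M_n(B)\to\ell^\infty(Z,\cB(H^n)).
$$
Its image is generated by $M_n(D)$ and the functions $\theta_{\eta_i,\eta_j}$, and the latter belong to $E(M_n(I))$. These generators preserve $\cQ$, so the whole image does.

For each $z$, evaluation at $z$ extends from $M_n(I)$ to a unital representation $b\mapsto b(z)$ of $M_n(M(I))$ on its essential subspace, which contains $\omega$. Write $b\omega$ for the map $z\mapsto b(z)\omega$. If $c_0\in M_n(I)$ satisfies $E(c_0)=\theta_{\omega,\omega}$, then $b\omega=E(bc_0)\omega$. Consequently $b\omega\in\cQ$, and strict convergence $b_i\to b$ implies uniform convergence $b_i\omega\to b\omega$.

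\smallskip
{\bf Step 2. A commutator unitary.} Fix $k$, take $\cQ=\cQ(Z_k,\xi)$ and $N\geq4\pi k$, and let $\eta_j(\xi,t)=\gamma(\xi,jt/N)$. Then $\|\eta_j-\eta_{j-1}\|\leq1/4$. Put $p_j=\theta_{\eta_j,\eta_j}$ and
$$
v_j=\theta_{\eta_j,\eta_{j-1}}+(1-p_j)(1-p_{j-1})\in1+E(M_n(I)).
$$
Since $v_j-1=\theta_{\eta_j-\eta_{j-1},\eta_{j-1}}-p_j(1-p_{j-1})$, we have $\|v_j-1\|\leq1/2$. Also $v_j\eta_{j-1}=\eta_j$ and $v_j^*\eta_j=\eta_{j-1}$. So the unitary $v_j|v_j|^{-1}$ is within $1$ of the identity and carries $\eta_{j-1}$ to $\eta_j$. It equals $E(e^{ig_j})$ for a self-adjoint $g_j\in M_n(I)$.

The unitary $w=e^{ig_N}\cdots e^{ig_1}$ satisfies $w\omega=\gamma$. By Lemma \ref{L:B} and Proposition \ref{P:CU}, $w\in CU(M_n(B))$. Approximate $w$ within $1/4$ by a product of commutators of products of exponentials. Then replace each of the finitely many exponents by a strict approximant from $M_n(A)$. Products and exponentials are strictly continuous on bounded sets, so we obtain
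$$
u\in DU(M_n(A))\quad\text{with}\quad\|u\omega-\gamma\|\leq1/2 .
$$

\smallskip
{\bf Step 3. Its exponential rank.} Suppose that $u=e^{ih_m}\cdots e^{ih_1}$ with $h_j=h_j^*\in M_n(A)$. Define the following maps on $Z_k$:
$$
\zeta_j=e^{ih_j}\cdots e^{ih_1}\omega,\qquad \mu_j=\langle h_j\zeta_{j-1},\zeta_{j-1}\rangle,\qquad \lambda_j=e^{i(\mu_j+\dots+\mu_m)},
$$
with $\zeta_0=\omega$ and $\lambda_{m+1}=1$. Apply Lemma \ref{L:two} to the operators $h_j(z)-\mu_j(z)$. It shows that the broken line through
$$
\lambda_j\zeta_{j-1},\qquad\lambda_j(1+h_j-\mu_j)\zeta_{j-1},\qquad\lambda_{j+1}\zeta_j
$$
is uniformly bounded away from zero. These three maps belong to $\cQ$ by Step 1. Concatenate these lines for $j=1,\dots,m$, and add the segment from $\zeta_m=u\omega$ to $\gamma$, on which the norm is at least $1/2$. The result joins $\lambda_1\omega$ to $\gamma$ and has $2m$ intermediate vertices. Proposition \ref{P:broken}, applied to the reversed line, gives $k\leq4m$. Thus $cer(u)\geq k/4$. As $k$ is arbitrary, $cer$ is unbounded on $DU(M_n(A))$, and so is $cel$ by (\ref{E:rank}).

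\smallskip
{\bf Step 4. Real rank.} Suppose that $RR(M_n(A))\leq k-1$. Let $Z$ be the closed unit ball of $(H^n)^k$, and apply Step 1 to
$$
\eta_j(x)=x_j-i\operatorname{Im}\langle x_j,\omega\rangle\,\omega,\qquad1\leq j\leq k .
$$
As $\langle\eta_j,\omega\rangle$ is real, the element $\theta_{\eta_j,\omega}+\theta_{\omega,\eta_j}-\theta_{\omega,\omega}\theta_{\eta_j,\omega}$ is self-adjoint and maps $\omega$ to $\eta_j$. Lift these elements to $M_n(I)$, approximate them strictly, and use the assumption on the real rank. We get self-adjoint $a_1,\dots,a_k\in M_n(A)$ and $c>0$ with $\sum_ja_j^2\geq c$ and $\|a_j\omega-\eta_j\|\leq1/(2k)$. The map
$$
\sigma_j(x,s)=x_j+s(a_j(x)\omega-\eta_j(x))
$$
satisfies the hypotheses of Lemma \ref{L:degree} on the open unit ball, with $x^0=0$. But $\sigma_j(x,1)$ is the sum of $a_j(x)\omega$ and a real multiple of $i\omega$, and $\operatorname{Re}\langle a_j(x)\omega,i\omega\rangle=0$. Hence $\|\sigma(x,1)\|^2\geq\sum_j\|a_j(x)\omega\|^2\geq c$, a contradiction.
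\end{proof}

\section{Main Theorem}

We now construct a simple algebra to which Theorem \ref{T:mult} applies. The first lemma approximately realizes inside $D$ the evaluation of $B$ at a point of $\Omega$.

\begin{lem}\label{L:rho}
Let $F\subset B$ be compact, $b_0\in B$ and $\eps>0$. There is an $(F,\eps)$-multiplicative ucp map $\rho:B\to D$ such that $\|\rho(d)-d\|\leq\eps$ for $d\in F\cap D$ and $\|\rho(b_0)\|\geq\|b_0\|-\eps$.
\end{lem}

\begin{proof}
Let $D_\infty=\ell^\infty(D)/c_0(D)$, represented faithfully and unitally on a Hilbert space $\mathcal L$. Proposition \ref{P:exc} gives a positive $e\in D_\infty$ of norm one with $ede=\nu(d)e^2$ for $d\in D$. The compression of $d$ to $\mathcal L_0=\overline{e\mathcal L}$ is then the scalar $\nu(d)$. Hence $W(d\xi_\nu\otimes v)=dv$ defines an isometry $W:H\otimes\mathcal L_0\to\mathcal L$ with $W(d\otimes1)=dW$. Define a homomorphism $\iota$ on $\cK(H)\otimes C_0((0,1])$ by
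$$
\iota(T\otimes f)=W(T\otimes f(e)|_{\mathcal L_0})W^*.
$$
It sends $\theta_{d\xi_\nu,d'\xi_\nu}\otimes f$ to $df(e)d'^*$, so its range lies in $D_\infty$. It also commutes with multiplication by $D$.

Choose $x\in\Omega$ with $\|b_0(x)\|>\|b_0\|-\eps/2$. For $b\in B$, the function $\hat b(t)=b(tx)-q(b)$ belongs to $C_0((0,1],\cK(H))$. So
$$
\Phi(b)=q(b)+\iota(\hat b)
$$
defines a unital homomorphism $B\to D_\infty$ which fixes $D$. Compressing by $W$ and using $1\in Sp(e)$, we get $\|\Phi(b)\|\geq\|b(x)\|$.

Since $I$ is separable and nuclear, $\Phi|_I$ lifts to a sequence of completely positive contractions $L_j:I\to D$. For a positive contraction $p\in I$, define ucp maps
$$
\rho_j(b)=L_j(p^{1/2}bp^{1/2})+(1-L_j(p))^{1/2}q(b)(1-L_j(p))^{1/2}.
$$
The sequence $(\rho_j(b))_j$ represents the image under $\Phi$ of
$$
p^{1/2}bp^{1/2}+(1-p)^{1/2}q(b)(1-p)^{1/2}.
$$
As $p$ runs through a quasicentral approximate unit of $I$, this element tends to $b$, uniformly on compact sets. Fix $p$ far enough out. Then $\rho_j$ has the first two required properties for all large $j$, and the third for infinitely many $j$.
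\end{proof}

Fix a strictly positive element $y\in I$. A bounded sequence $(b_m)$ in $M(I)$ converges strictly if and only if $(b_my)$ and $(b_m^*y)$ converge in norm.

\begin{lem}\label{L:phi}
Let $F\subset B$ be compact, $b_0\in B$ and $\eps>0$. There is a ucp map $\varphi:B\to B$ such that
\begin{enumerate}
\item $\varphi$ is $(F,\eps)$-multiplicative;
\item $\|\varphi(d)-d\|\leq\eps$ for $d\in F\cap D$;
\item $\|(\varphi(b)-b)y\|\leq\eps$ for $b\in F$;
\item $\|q(\varphi(b_0))\|\geq\|b_0\|-\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the method of \cite{Vo}. Let $M\geq1$ bound the norm on $F$, and put $\delta=\eps/(4M)$. Take $\rho$ from Lemma \ref{L:rho} for the compact set $\bigcup_t\beta_t(F)$, the element $b_0$ and the tolerance $\delta$. Choose $N$ such that $\|\beta_s(b)-\beta_t(b)\|\leq\delta$ for $b\in F$ and $|s-t|\leq1/N$. Define ucp maps of $B$ into itself by
$$
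\alpha_j=\beta_{1-j/N}\quad(0\leq j\leq N),\qquad \alpha_{N+j}=\rho\circ\beta_{j/N}\quad(1\leq j\leq N).
$$
Each is $(F,\delta)$-multiplicative and moves the elements of $F\cap D$ by at most $\delta$. Consecutive maps differ by at most $2\delta$ on $F$. Moreover $\alpha_0=\mathrm{id}$ and $\alpha_{2N}=\rho$.

Take consecutive terms $e_0,\dots,e_{2N-1}$ of an approximate unit of $I$ which is quasicentral for $B$ and satisfies $e_{j+1}e_j=e_j$. Put $e_{-1}=0$, $e_{2N}=1$ and $g_j=e_j-e_{j-1}$. The $g_j$ are commuting positive elements with sum $1$, and $g_ig_j=0$ for $|i-j|>1$. Let
$$
\varphi(b)=\sum_{j=0}^{2N}g_j^{1/2}\alpha_j(b)g_j^{1/2}.
$$
This map is ucp, and $q\circ\varphi=\rho$, which gives (4).

Now move the $e_j$ far out in the approximate unit, keeping $N$ fixed. Uniformly for $a,b\in F$, the element $\varphi(a)\varphi(b)-\varphi(ab)$ becomes arbitrarily close to
$$
\sum_{|i-j|\leq1}(g_ig_j)^{1/2}\big(\alpha_i(a)\alpha_j(b)-\alpha_i(ab)\big)(g_ig_j)^{1/2}.
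$$
This has norm at most $3M\delta$, because $\sum_{i,j}g_ig_j=1$. So (1) holds eventually. In the same way $\varphi(d)-d$ becomes close to $\sum_jg_j^{1/2}(\alpha_j(d)-d)g_j^{1/2}$, which gives (2). Finally $g_0\to1$ and $g_j\to0$ strictly for $j\geq1$, which gives (3).
\end{proof}

Together with Remark \ref{R:retract}, the next result is the Main Theorem of the introduction. We write $T(A)$ for the tracial state space, which may be empty.

\begin{thm}\label{T:main}
Let $D$ be a unital simple separable infinite dimensional $C^*$-algebra. There is a unital inclusion $D\subset A$, with $A$ simple and separable, and nuclear if $D$ is nuclear, such that
\begin{enumerate}
\item $D$ is an asymptotic deformation retract of $A$;
\item the restriction map $T(A)\to T(D)$ is an affine homeomorphism;
\item $cel_{CU}(M_n(A))=cer_{CU}(M_n(A))=RR(M_n(A))=\infty$ for all $n\geq1$.
\end{enumerate}
\end{thm}

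\begin{proof}
{\bf Step 1. The connecting maps.} Let $(b_i)_{i\geq1}$ be dense in $B$, and let $P$ be a countable dense subset of $B_+$. List the elements of $\bN\times P$ as $(n_m,a_m)$, $m\geq1$, with repetitions allowed and $n_m\leq m$.

We choose inductively compact sets $F_m\subset B$, numbers $0<\eps_m<1/4$ and ucp maps $\varphi_m:B\to B$. Write $\varphi_{n,m}=\varphi_{m-1}\circ\dots\circ\varphi_n$ and $\varphi_{m,m}=\mathrm{id}$. Once $\varphi_1,\dots,\varphi_{m-1}$ are given, let
$$
S_m=\{\varphi_{n,m}(b_i):n,i\leq m\}.
$$
Choose $F_m$ and $\eps_m$ as follows, omitting for $m=1$ the conditions which refer to $m-1$.
\begin{enumerate}
\item[(a)] $F_m$ is self-adjoint, is invariant under all $\beta_t$, and contains $S_m$, $F_{m-1}$ and $\varphi_{m-1}(F_{m-1})$. Also $\eps_m\leq\eps_{m-1}/2$.
\item[(b)] If a state $\tau$ of $B$ satisfies $|\tau(ab-ba)|\leq4\eps_m$ for $a,b\in F_m$, then $|\tau(b-q(b))|<1/m$ for $b\in S_m$.
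\item[(c)] Let $a'=\varphi_{n_{m-1},m}(a_{m-1})$. If $\|q(a')\|>1/2$, then $\|\psi(a')\|>1/2$ for every $(F_m,2\eps_m)$-multiplicative ucp map $\psi$ from $B$ to a nonzero unital $C^*$-algebra.
\end{enumerate}
Conditions (b) and (c) hold when $F_m$ is large enough and $\eps_m$ is small enough. For (b), this follows from compactness of the state space, since tracial states vanish on $I$. For (c), the element $(a'-\frac12)_+^3$ is full by Lemma \ref{L:B}. Hence $\sum_iz_i^*(a'-\frac12)z_i=1$ for finitely many $z_i\in(a'-\frac12)_+B$. If $\psi$ is sufficiently multiplicative, then $\sum_i\psi(z_i)^*(\psi(a')-\frac12)\psi(z_i)$ is close to $1$, which rules out $\psi(a')\leq\frac12$.

Now take $\varphi_m$ from Lemma \ref{L:phi}, for $F_m$, $\eps_m$ and $b_0=\varphi_{n_m,m}(a_m)$. Summing the errors and using (a), we obtain for all $m\geq n$:
\begin{equation}\label{E:errors}
\begin{gathered}
\varphi_{n,m}\text{ is }(F_n,2\eps_n)\text{-multiplicative},\\
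\|\varphi_{n,m}(d)-d\|\leq2\eps_n\ \ (d\in F_n\cap D),\qquad\|(\varphi_{n,m}(b)-b)y\|\leq2\eps_n\ \ (b\in F_n).
\end{gathered}
\end{equation}

\smallskip
{\bf Step 2. The limit.} This step follows \cite{BK}. Let $C\subset\ell^\infty(B)$ be the closure of the self-adjoint linear space of sequences $c=(c_m)$ with $c_{m+1}=\varphi_m(c_m)$ for all large $m$. It contains $c_0(B)$. The sequences which eventually equal $(\varphi_{n,m}(b_i))_m$, for some $n$ and $i$, are dense in $C$, and they satisfy $c_m\in S_m\subset F_m$ eventually. All maps below are contractions, so it suffices to check limit statements on these sequences.

For two such sequences, (\ref{E:errors}) gives $\|\varphi_{n,m}(c_nc_n')-c_mc_m'\|\leq2\eps_n$ when $m\geq n$ and $n$ is large. Hence $C$ is a $C^*$-algebra. Put
$$
A=C/c_0(B),
$$
and write $[c]$ for the class of $c$. This algebra is separable. The sets $F_n\cap D$ increase and eventually contain each $q(b_i)$. So (\ref{E:errors}) shows that $C$ contains the constant sequences from $D$, and $D\subset A$ unitally. The ucp maps
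$$
\psi_n:B\to A,\qquad\psi_n(b)=[(\varphi_{n,m}(b))_{m\geq n}],
$$
are $(F_n,2\eps_n)$-multiplicative, and move the elements of $F_n\cap D$ by at most $2\eps_n$. Also $\psi_n=\psi_{n+1}\circ\varphi_n$, and $\psi_n(c_n)\to[c]$ for $c\in C$.

The maps
$$
c\mapsto(c_1,\dots,c_n,\varphi_{n,n+1}(c_n),\varphi_{n,n+2}(c_n),\dots)
$$
factor through $B^{\oplus n}$ by ucp maps and converge pointwise to $\mathrm{id}_C$. If $D$ is nuclear, then $B$ is nuclear, and hence so are $C$ and its quotient $A$.

\smallskip
{\bf Step 3. Simplicity.} Suppose that a proper closed ideal $J$ of $A$ contains a positive element $a$ of norm one. Choose $(n,b)\in\bN\times P$ with $\|\psi_n(b)-a\|<1/4$, and $m$ with $(n_m,a_m)=(n,b)$. Then $\|\varphi_{n,m}(b)\|\geq\|\psi_n(b)\|>3/4$. By Lemma \ref{L:phi}(4), the element $a'=\varphi_{n,m+1}(b)$ satisfies $\|q(a')\|>1/2$. Apply (c) at stage $m+1$ to $\psi_{m+1}$ followed by the quotient map. It shows that $\psi_n(b)$ has norm greater than $1/2$ in $A/J$. This contradicts $a\in J$.

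\smallskip
{\bf Step 4. Proof of (3).} By (\ref{E:errors}), every $c\in C$ converges strictly in $M(I)$. The strict limit defines a unital homomorphism $A\to M(I)$, which is injective by Step 3. Regarding $A$ as a subalgebra of $M(I)$, we have $\|(\psi_n(b)-b)y\|\leq2\eps_n$ for $b\in F_n$. Hence $\psi_n(b)\to b$ strictly for every $b\in B$, and Theorem \ref{T:mult} applies.

\smallskip
{\bf Step 5. Proof of (2).} A tracial state $\tau$ of $D$ extends to the tracial state $[c]\mapsto\lim_{\mathcal U}\tau(q(c_m))$, where $\mathcal U$ is a free ultrafilter. Conversely, let $\tau\in T(A)$. The state $\tau\circ\psi_m$ satisfies the hypothesis of (b). Therefore
$$
\tau([c])=\lim_m\tau(\psi_m(c_m))=\lim_m\tau(\psi_m(q(c_m)))=\lim_m\tau(q(c_m)).
$$
So $\tau$ is determined by its restriction to $D$. The restriction map is thus a continuous affine bijection between compact sets.

\smallskip
{\bf Step 6. Proof of (1).} For $(s,t)\in[0,1]^2$ define ucp maps
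$$
\Lambda_m^{(s,t)}:C\to A,\qquad\Lambda_m^{(s,t)}(c)=\psi_{m+1}\beta_s\varphi_m\beta_t(c_m).
$$
They depend pointwise continuously on $(s,t)$. By (a), Lemma \ref{L:phi} and (\ref{E:errors}), the following hold as $m\to\infty$, uniformly in the parameters.
\begin{enumerate}
\item[(i)] The maps are asymptotically multiplicative. They tend to $0$ on $c_0(B)$ and to the identity on $D$.
\item[(ii)] $\Lambda_m^{(1,1)}(c)=\psi_m(c_m)\to[c]$.
\item[(iii)] If $st=0$, then $\dist(\Lambda_m^{(s,t)}(c),D)\to0$. Indeed, $\beta_0$ maps each $F_j$ into $F_j\cap D$, and the maps applied after it almost fix this set.
\item[(iv)] $\Lambda_m^{(s,1)}(c)-\Lambda_{m+1}^{(1,s)}(c)=\psi_{m+1}\beta_s(\varphi_m(c_m)-c_{m+1})\to0$.
\end{enumerate}
Let $p:[0,1]\to[0,1]^2$ run along the axes from $(1,0)$ through $(0,0)$ to $(0,1)$. For $m\leq r<m+1$ and $v\in[0,1]$, put
$$
\Theta_r(c)(v)=\Lambda_m^{(1-v)p(r-m)+v(1,1)}(c).
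$$
The function $r\mapsto\Theta_r(c)\in C([0,1],A)$ is continuous apart from jumps at the integers. The jumps tend to zero by (iv), so this function is asymptotic to a continuous one. By (i), we obtain an asymptotic morphism $A\to C([0,1],A)$. By (i), (ii) and (iii), it satisfies Definition \ref{D:retract}.
\end{proof}

\section{Exponential length, classification and proper infiniteness}

We call a unital $C^*$-algebra \emph{classifiable} if it is simple, separable, nuclear, $\cZ$-stable and satisfies the UCT. Such algebras are determined up to isomorphism by their $K$-groups, the class of the unit, the tracial simplex and the pairing of traces with $K_0$ (see \cite[Theorem A]{CGSTW} and the references there).

\begin{thm}
Let $D$ be a unital classifiable $C^*$-algebra. There is a unital simple separable nuclear $C^*$-algebra $A$ satisfying the UCT, with the same Elliott invariant as $D$, such that
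$$
A\otimes\cZ\cong D,\qquad A\not\cong D,\qquad cel_{CU}(A)=\infty .
$$
\end{thm}

\begin{proof}
Take $A$ from Theorem \ref{T:main}. By that theorem and Remark \ref{R:retract}, the inclusion $D\subset A$ is a $KK$-equivalence and induces an isomorphism of Elliott invariants. So $A$ satisfies the UCT, $A\otimes\cZ$ is classifiable, and $A\otimes\cZ\cong D$. A classifiable algebra has stable rank one or is purely infinite \cite{Ro04}, and in both cases its real rank is at most one \cite{BP}. Since $RR(A)=\infty$, we have $A\not\cong D$.
\end{proof}

For example, $D=\cZ$ gives a simple nuclear algebra $A$ with a unique trace and no nontrivial projections, for which $cel_{CU}(M_n(A))=\infty$. By Theorem B, $cel_{CU}(M_n(A\otimes\cZ))=2\pi$.

\begin{thm}\label{T:O2}
There is a unital simple separable nuclear $C^*$-algebra $A$, containing $\cO_2$ unitally, such that $U(A)$ is connected, all its homotopy groups vanish, and
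$$
cel(A)=cer(A)=RR(A)=\infty .
$$
\end{thm}

\begin{proof}
The group $U(\cO_2)$ is weakly contractible, since its homotopy groups are the $K$-groups of $\cO_2$ \cite{Th}. Apply Theorem \ref{T:main} and Remark \ref{R:retract} to $D=\cO_2$.
\end{proof}

Thus $\cO_\infty$-stability cannot be replaced by proper infiniteness in Theorem C, even at the cost of larger constants.

\begin{cor}
The full unital free product $\cO_\infty*\cO_\infty$ has infinite exponential length and infinite exponential rank.
\end{cor}

\begin{proof}
Let $A$ be as in Theorem \ref{T:O2}. Choose unitaries $u_1,u_2,\dots$ generating $A$, and isometries $s_1,s_2,\dots$ in $A$ with orthogonal ranges. The families $(s_j)$ and $(s_ju_j)$ define a surjection $\cO_\infty*\cO_\infty\to A$. Elements of $U_0(A)$ lift to the identity component, and homomorphisms increase neither $cel(u)$ nor $cer(u)$.
\end{proof}

\end{document}
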